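\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}} \def\bE{\mathbb{E}} \def\bN{\mathbb{N}}
\def\bP{\mathbb{P}} \def\bQ{\mathbb{Q}} \def\bR{\mathbb{R}} \def\bS{\mathbb{S}}
\def\cA{\mathcal{A}} \def\cC{\mathcal{C}} \def\cD{\mathcal{D}}
\def\cE{\mathcal{E}} \def\cF{\mathcal{F}} \def\cG{\mathcal{G}}
\def\cI{\mathcal{I}} \def\cL{\mathcal{L}} \def\cM{\mathcal{M}}
\def\cN{\mathcal{N}} \def\cR{\mathcal{R}} \def\cS{\mathcal{S}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\vd}{\mathrm{d}}
\newcommand{\ud}{\,\mathrm{d}}
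\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title[The Kolmogorov property for wave maps]{The Kolmogorov property for wave maps \\ in thermal equilibrium in dimension $1+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brze\'zniak and Jendrej discretised the wave maps equation with values in $\bS^d$ and Brownian data on the light cone. They proved that a subsequence of the discrete solutions converges in law to a field invariant under time-like translations. We prove that, for every $d\ge2$, each non-zero translation of this field is a Kolmogorov automorphism. In particular, the time evolution is mixing of all orders and has countable Lebesgue spectrum. The main step is to show that adding one random soliton to the field produces an absolutely continuous law.

We also prove that the whole sequence of discrete solutions converges almost surely, with a uniform error of exact order $\sqrt{\delta\log(1/\delta)}$ for mesh size $\delta$, and that the two-point function of the limit decays at least polynomially.
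\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Throughout the paper, $d\ge2$. In the null coordinates $(u,v)=(t+x,t-x)$, a wave map with values in $\bS^d\subset\bR^{d+1}$ is a solution of
\[
\partial_u\partial_v\phi=-(\partial_u\phi\cdot\partial_v\phi)\phi .
\]
To model thermal equilibrium, one takes for $\phi_+=\phi(\cdot,0)$ and $\phi_-=\phi(0,\cdot)$ two Brownian motions on $\bS^d$, which start from a common uniformly distributed point and are independent given that point.

Brze\'zniak and Jendrej \cite{BJ} gave a meaning to this problem through a numerical scheme. For $\delta=2^{-N}$, define $Y:\bN^2\to\bS^d$ by $Y(k,0)=\phi_+(k\delta)$, $Y(0,l)=\phi_-(l\delta)$ and
\begin{equation}\label{eq:scheme}
Y(k+1,l+1)=\cR_{Y(k+1,l)+Y(k,l+1)}Y(k,l),
\end{equation}
where $\cR_P=2|P|^{-2}PP^T-I$ and $\cR_0=-I$. Let $\Phi_N:[0,\infty)^2\to\bR^{d+1}$ be the bilinear interpolation of the values $\Phi_N(k\delta,l\delta)=Y(k,l)$. The main result of \cite{BJ}, Theorem 4.11 there, is the following.

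\begin{theorem*}[Brze\'zniak and Jendrej, 2022]
A subsequence of $(\Phi_N)$ converges in law, for the locally uniform topology, to a continuous $\bS^d$-valued field. The law of the limit is invariant under translations by elements of $[0,\infty)^2$. Almost surely, on each bounded set, the limit has modulus of continuity $O(\sqrt{\rho\log(1/\rho)})$ as $\rho\to0$.
\end{theorem*}

This leaves two questions.
\begin{itemize}
\item Does the scheme converge, and at what rate?
\item Does the field lose the memory of its past, and in how strong a sense?
\end{itemize}

\subsection{Main results}
Our first result answers the first question. In particular, it gives the uniqueness asked for in \cite[Remark 4.14]{BJ}.

\begin{mainthm}\label{thm:1}
The sequence $\Phi_N$ converges almost surely, locally uniformly, to a field $\phi$. For every $L>0$, the errors $\varepsilon_N=\sup_{[0,L]^2}|\Phi_N-\phi|$ satisfy almost surely
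\[
0<\liminf_{N\to\infty}\frac{\varepsilon_N}{\sqrt{N2^{-N}}}\le\limsup_{N\to\infty}\frac{\varepsilon_N}{\sqrt{N2^{-N}}}<\infty .
\]
\end{mainthm}

The law of $\phi$ extends uniquely to a probability measure $\mathbf P$ on $C(\bR^2;\bS^d)$ invariant under all the translations $T_z\phi=\phi(z+\cdot)$. An invertible measure-preserving transformation is a \emph{Kolmogorov automorphism} if each of its non-trivial factors has positive entropy. The main result of the paper is the following strengthening of the invariance proved in \cite{BJ}.

\begin{mainthm}\label{thm:2}
For every $d\ge2$ and every $z\in\bR^2\setminus\{0\}$, the translation $T_z$ is a Kolmogorov automorphism of $\mathbf P$. In particular, it is mixing of all orders and has countable Lebesgue spectrum.
\end{mainthm}

The difficulty lies in the time-like and light-like directions, where finite speed of propagation gives no independence. The restriction on $d$ is necessary: for $d=1$, the function $\phi(0,0)\cdot\phi(0,1)$ is invariant under $T_{(1,0)}$.

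Theorem~\ref{thm:2} gives no rate of mixing. A separate argument provides one for the two-point function.

\begin{mainthm}\label{thm:3}
There exists $C=C(d)$ such that $|\bE\,\phi(0)\cdot\phi(z)|\le C|z|^{-1/12}$ for all $z\ne0$.
\end{mainthm}

We do not know whether the time evolution is a Bernoulli flow, which would be stronger than Theorem~\ref{thm:2}. We do not expect the exponent in Theorem~\ref{thm:3} to be optimal.

\subsection{Related works}
Bringmann, L\"uhrmann and Staffilani \cite{BLS} proved local well-posedness for wave maps with Brownian Cauchy data and any compact target. Bringmann \cite{Bri} proved global well-posedness and invariance of the Gibbs measure when the target is a compact Lie group. These works regularise the data rather than the equation, and their main theorems do not concern ergodic properties. We use only the notion of solution of \cite{BJ}.

Ergodic properties in infinite volume were established for hard rods in \cite{AGL}, and for the sinh-Gordon equation by McKean \cite{McK}. The work closest to ours in method is that of Zhang and Liu \cite{ZL}, who prove that the KdV flow on the line is mixing for white noise. They combine a Hopf-type argument with double commutation at eigenvalues of the Lax operator. We also use a Hopf-type argument, but we create a new eigenvalue, and we apply the argument to tail events.

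The algebraic tools are classical. The Lax pair is due to Pohlmeyer \cite{Poh} and the dressing method to Zakharov and Mikhailov \cite{ZM}; see Terng and Uhlenbeck \cite{TU} for wave maps into symmetric spaces. The solution of the characteristic problem by factorisation of loops goes back to Krichever \cite{Kri}. Brander \cite{Bra} showed that the factorisation is global, and Dorfmeister and Sterling \cite{DS} used it at low regularity. For $d=2$, the scheme \eqref{eq:scheme} and its Lax pair appear in the work of Bobenko and Pinkall \cite{BP}, and the discrete factorisation formula in that of Kobayashi \cite{Kob}. Lemma~\ref{lem:burke} below is in the spirit of the Matsumoto--Yor theorem and of the Brownian Burke theorems, see \cite{OY,OC}. Proposition~\ref{prop:soliton} plays the role that spectral averaging \cite{SW} has for self-adjoint operators.

\subsection{Organisation of the paper}
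In Section~\ref{sec:conv}, we represent the discrete and the limiting fields by loops of matrices, and prove Theorem~\ref{thm:1}. Section~\ref{sec:darboux} contains the algebra of the Darboux transformations $\Delta_p$, which depend on a complex number $\mu$ and a null line $p\subset\bC^{d+1}$.

In Section~\ref{sec:random}, we apply them to the random field. If $p$ is an Oseledets line $E_i$ of the Lax system at $\mu$, we obtain a measure-preserving map $B_i$. If $p$ is a generic combination of two adjacent lines $E_i$ and $E_k$, then $\Delta_p$ adds a soliton. The new field resembles the image under $B_i$ on one side of the soliton, and the image under $B_k$ on the other side. We show that its law, averaged over $\mu$, is absolutely continuous.

Theorems~\ref{thm:2} and~\ref{thm:3} are proved in Section~\ref{sec:ergodic}. A function $f$ coming from a factor of zero entropy can be read from the remote future, and also from the remote past. The soliton passes between the two, so $f\circ B_i=f\circ B_k$. A chain of such identities makes $f$ invariant under $B_1^2$, which is ergodic.

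\subsection{Notation}
The standard basis of $\bC^{d+1}$ is $e_0,\dots,e_d$. We write $q=(q_0,q')$ and identify $\bR^d$ with $e_0^\perp\subset\bR^{d+1}$. The product $p\cdot q=p^Tq$ is \emph{bilinear}, and the words orthogonal, null and isotropic refer to it. We often use the same letter for a non-zero vector and for its line. We set
\[
G=SO(d+1,\bC),\quad K=SO(d)\subset G,\quad \sigma=\cR_{e_0},\quad X(a)=ae_0^T-e_0a^T\ \ (a\in\bC^d).
\]
Let $m=\lfloor (d+1)/2\rfloor$. For $0\le j\le m$, $\cG_j$ is the manifold of isotropic subspaces of dimension $j$. It is connected, except that $\cG_m$ has two components when $d$ is odd. The symbol $\circ\,\vd$ denotes the Stratonovich differential.

\section{Convergence of the discrete wave maps}\label{sec:conv}

\subsection{Loops and frames}
Let $\cA$ be the Banach algebra of $(d+1)\times(d+1)$ matrix functions on the unit circle with summable Fourier coefficients. Consider the group of $g\in\cA$ such that
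\begin{equation}\label{eq:sym}
g(\lambda)^Tg(\lambda)=I,\qquad g(\bar\lambda)=\overline{g(\lambda)},\qquad g(-\lambda)=\sigma g(\lambda)\sigma,
\end{equation}
and let $\Lambda$ be the path component of $I$ in it. Let $\Lambda_+$ be the subgroup of loops in $\Lambda$ which extend holomorphically inside the circle with $g(0)\in K$. Let $\Lambda_-$ be the subgroup of those which extend outside with $g(\infty)\in K$. Then $\Lambda_+\cap\Lambda_-=K$. The next lemma is essentially contained in \cite{Bra}.

\begin{lemma}\label{lem:birkhoff}
Every $g\in\Lambda$ is uniquely of the form $g=h_+h_-^{-1}$, with $h_\pm\in\Lambda_\pm$ and $h_-(\infty)=I$. The factors are locally Lipschitz functions of $g$. If $g$ is holomorphic on $\bC^*$, so are $h_\pm$, and they depend continuously on $g$ for locally uniform convergence.
\end{lemma}
\begin{proof}
By the Birkhoff--Gohberg--Krein theorem \cite{CG}, $g=h_+\diag(\lambda^{n_i})h_-^{-1}$, where $h_+^{\pm1}\in\cA$ extend holomorphically inside and $h_-^{\pm1}\in\cA$ outside. Since $\det g=1$, we have $\sum n_i=0$. Suppose that $n_i>0$, and set $f_+=h_+e_i$ and $f_-=\lambda^{-n_i}h_-e_i$. Then $f_+=gf_-$, so \eqref{eq:sym} gives
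\[
\overline{f_+(\bar\lambda)}\cdot f_+(\lambda)=\overline{f_-(\bar\lambda)}\cdot f_-(\lambda),\qquad|\lambda|=1 .
\]
Both sides vanish by Liouville's theorem, whence $f_+(0)=0$, which is absurd. So all the $n_i$ vanish.

Liouville's theorem also gives uniqueness when $h_-(\infty)=I$, and uniqueness implies that $h_\pm$ satisfy \eqref{eq:sym}. Let $\Pi_-$ be the projection on negative Fourier modes. The equation $\Pi_-(gh_-)=0$ is a linear equation for $h_--I$, and its operator $f\mapsto\Pi_-(gf)$ has the bounded inverse $f\mapsto h_-\Pi_-(h_+^{-1}f)$. This gives the Lipschitz dependence, and then $h_\pm\in\Lambda_\pm$ by connectedness. The last claim follows from $h_+=gh_-$.
\end{proof}

It follows that for $g,g'\in\Lambda$ the set $[g,g']:=g\Lambda_-\cap g'\Lambda_+$ is a single coset of $K$, and that it is a locally Lipschitz function of $(g,g')$.

\begin{definition}
A \emph{frame} on a possibly unbounded rectangle is a continuous map $F$ with values in $\Lambda/K$ such that
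\[
F(u,v)^{-1}F(u',v)\in\Lambda_+,\qquad F(u,v)^{-1}F(u,v')\in\Lambda_-
\]
for all $u,u',v,v'$. We write $F(z;\lambda)$ for the value at $\lambda$ of a representative of $F(z)$.
\end{definition}

Equivalently, $F(u,v)=[F(u,v'),F(u',v)]$. A \emph{down-right path} is a locally finite concatenation of segments directed by $(1,0)$ or $(0,-1)$. Consider a continuous $\Lambda$-valued function on such a path, with increments in $\Lambda_+$ on horizontal segments and in $\Lambda_-$ on vertical ones. By the last formula, it extends uniquely to a frame on the rectangle spanned by the path.

\subsection{Frames of discrete wave maps}
Let $\cC(\xi)=(I+X(\xi))(I-X(\xi))^{-1}$. For $\xi\in\bR^d$, this is the rotation which moves $e_0$ towards $\xi$ by the angle $2\arctan|\xi|$. If $|\xi|<1$, the loop $\cC(\lambda^{\pm1}\xi)$ belongs to $\Lambda_\pm$. We recall the Lax pair of \cite{BP}.

\begin{lemma}\label{lem:cell}
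Let $\xi,\eta\in\bR^d$ have norms less than $1$. There exist $\xi^*,\eta^*\in\bR^d$ with $|\xi^*|=|\xi|$, $|\eta^*|=|\eta|$ and
\[
\cC(\lambda\xi)\,\cC(\eta^*/\lambda)K=\cC(\eta/\lambda)\,\cC(\lambda\xi^*)K .
\]
Moreover, $\cC(\xi)\cC(\eta^*)e_0=\cR_{\cC(\xi)e_0+\cC(\eta)e_0}\,e_0$.
\end{lemma}
\begin{proof}
We may assume that $d=2$ and, by analyticity, that $\lambda$ is real. Identify $\bR^2$ with $\bC$, and use the stereographic coordinate $w$ in which $\cC(\xi)$ is the map $w\mapsto(w+\xi)/(1-\bar\xi w)$. Let $\zeta=(1+\bar\xi\eta)/(1+\xi\bar\eta)$, $\xi^*=\zeta\xi$ and $\eta^*=\bar\zeta\eta$. Multiplying $2\times2$ matrices gives the first identity, with the factor $\diag(\zeta,\bar\zeta)$ on the right.

The point $\cC(\xi)\cC(\eta^*)e_0$ has the coordinate
\[
w_*=\frac{\xi(1+|\eta|^2)+\eta(1+|\xi|^2)}{1-|\xi\eta|^2},
\]
which satisfies $w_*-\bar w_*\xi\eta=\xi+\eta$. So the half-turn $w\mapsto(w_*-w)/(1+\bar w_*w)$ exchanges $\xi$ and $\eta$. It is therefore the reflection in the statement, and it sends $0$ to $w_*$.
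\end{proof}

\subsection{Brownian developments}
Let $\Gamma$ be a path made of horizontal and vertical segments, parametrised by arc length $s$, and let $a$ be a standard Brownian motion in $\bR^d$. The \emph{development} of $a$ along $\Gamma$ is the solution of
\begin{equation}\label{eq:dev}
\vd g(s;\lambda)=\lambda^{\pm1}g(s;\lambda)X(\circ\,\vd a),\qquad g(0;\lambda)=I,
\end{equation}
with the sign $+$ on horizontal and $-$ on vertical segments. The Picard series provides a version continuous in $s$ and holomorphic in $\lambda\in\bC^*$, whose suprema over compact sets have all moments. Its increments belong to $\Lambda_\pm$. The process $g(s;1)e_0$ is a Brownian motion on $\bS^d$, from which $a$ is recovered by anti-development. Modulo left multiplication by a constant loop, the law of $g$ depends neither on the origin nor on the orientation of $\Gamma$.

Suppose that $\Gamma$ is bounded, with dyadic vertices, and let $\delta=2^{-N}$. Define $g^N(0)=I$ and $g^N(k+1)=g^N(k)\,\cC(\lambda^{\pm1}\xi_k)$, where the $\xi_k$ are determined by $g^N(k;1)e_0=g(k\delta;1)e_0$.

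\begin{lemma}\label{lem:milstein}
Almost surely, $\max_k|\xi_k|<1$ for large $N$, and
\[
\max_k\operatorname{dist}_{\cA}\big(g(k\delta),\,g^N(k)K\big)=O(\sqrt{N\delta}).
\]
\end{lemma}
\begin{proof}
We follow the usual mean-square argument \cite{Mil}. Let
\[
U_k=g(k\delta;\lambda)g(k\delta;1)^{-1},\qquad U_k^N=g^N(k;\lambda)g^N(k;1)^{-1}.
\]
Since $U^N_kg(k\delta;1)\in g^N(k)K$, it suffices to estimate $U_k-U_k^N$. Write $U_{k+1}=U_kW_k$ and $U^N_{k+1}=U^N_kW^N_k$.

Consider a horizontal step, the vertical case being the same with $1/\lambda$ for $\lambda$. After conjugation by the orthogonal matrix $g(k\delta;1)$, the factors $W_k$ and $W_k^N$ become $\gamma(\lambda)\gamma(1)^{-1}$ and $\cC(\lambda\xi)\cC(\xi)^{-1}$. Here $\gamma=g(k\delta)^{-1}g(k\delta+\delta)$ is independent of the past, and $\cC(\xi)e_0=\gamma(1)e_0$. We replace $W_k^N$ by $I$ if $|\xi|>1/4$. This event has probability $O(\delta^n)$ for every $n$, so almost surely nothing is changed for large $N$.

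Let $\alpha$ be the increment of $a$. In every $L^n$, uniformly for $1/2\le|\lambda|\le2$,
\[
\gamma(\lambda)=I+\lambda X(\alpha)+\tfrac12\lambda^2X(\alpha)^2+\lambda^2\cL+O(\delta^{3/2}),
\]
where $\cL=O(\delta)$ is a matrix of L\'evy areas, with $\bE\cL=0$ and $\cL e_0=0$. Hence $\xi=\alpha/2+O(\delta^{3/2})$, and $\cC(\lambda\xi)$ has the same expansion without $\cL$. Conditionally on the past, $W_k-I$ and $W_k^N-I$ are thus $O(\delta^{1/2})$ with mean $O(\delta)$, while $W_k-W_k^N$ is $O(\delta)$ with mean $O(\delta^{3/2})$. We apply the Burkholder and Gronwall inequalities, first to $U^N$ and then to
\[
U_{k+1}-U_{k+1}^N=(U_k-U_k^N)W_k+U_k^N(W_k-W_k^N).
\]
This gives $\bE\max_k|U_k-U_k^N|^4\le C\delta^2$. By Cauchy's formula on the circles $|\lambda|=2^{\pm1}$, the same bound holds for the norm of $\cA$. So the error exceeds $\sqrt{N\delta}$ with probability $O(N^{-2})$, and the Borel--Cantelli lemma applies.
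\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We may realise the data as $\phi_\pm=Rg_\pm(\cdot\,;1)e_0$, where $g_\pm$ are independent Brownian developments along the two half-axes, and $R\in SO(d+1)$ is independent and uniform. Set
\begin{equation}\label{eq:field}
F(u,v)=[g_+(u),g_-(v)],\qquad \phi(z)=RF(z;1)e_0,
\end{equation}
and $F^N(k,l)=[g^N_+(k),g^N_-(l)]$. By Lemma~\ref{lem:cell} and induction, neighbouring values of $F^N$ differ by factors $\cC(\lambda^{\pm1}\xi)$, and $Y(k,l)=RF^N(k,l;1)e_0$.

The bracket is Lipschitz near any compact set. Lemma~\ref{lem:milstein} therefore shows that $F^N(k,l)$ is within $O(\sqrt{N\delta})$ of $F(k\delta,l\delta)$, uniformly on bounded sets. Hence $\Phi_N\to\phi$ locally uniformly. In particular, $\phi$ has the modulus of continuity found in \cite{BJ}, so the interpolation error is also $O(\sqrt{N\delta})$.

For the lower bound, take $u=(k+\frac12)\delta\le L$. By the expansion of $\gamma$, almost surely and uniformly in $k$,
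\[
|\phi(u,0)-\Phi_N(u,0)|=\big|a(u)-\tfrac12a(u-\tfrac\delta2)-\tfrac12a(u+\tfrac\delta2)\big|+O(\delta^{3/4}).
\]
On the right we have about $L2^N$ independent Gaussian vectors of covariance $\delta I/4$. Almost surely, the largest of their norms exceeds a constant multiple of $\sqrt{N\delta}$ for all large $N$.
\end{proof}

\subsection{The stationary frame}
Let $\Omega$ be the space of frames on $\bR^2$ with $F(0)=K$, whose values are holomorphic on $\bC^*$ and vary continuously for locally uniform convergence. The group $K$ acts on $\Omega$ on the left. On $\Omega/K$ we define
\[
T_zF=F(z)^{-1}F(z+\cdot),\qquad \cS_rF(u,v;\lambda)=F(r^{-2}u,r^2v;r\lambda)\quad(r>0).
\]
We identify functions on $\Omega/K$ with $K$-invariant functions on $\Omega$. Identities between transformations are understood on $\Omega/K$.

\begin{proposition}\label{prop:stationary}
There is a unique $K$-invariant probability measure $\bP$ on $\Omega$ such that the restriction of $F$ to every bounded down-right path has, modulo left multiplication, the law of the Brownian development. It is preserved by all the maps $T_z$ and $\cS_r$.
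\end{proposition}
\begin{proof}
Consider first the frame \eqref{eq:field} on the quadrant. By \cite[Lemma 4.7]{BJ}, the values of $Y$ along any down-right lattice path have the law of a stationary Brownian motion on $\bS^d$ sampled with step $\delta$. So, along a down-right path with dyadic vertices, $F^N$ has modulo left multiplication the law of $g^N$, up to an event of vanishing probability. Lemma~\ref{lem:milstein} shows that $F$ has the required law on this path. General paths follow by continuity.

A frame on a rectangle is determined by its left and bottom sides. Hence the translates of our law to the quadrants $[-n,\infty)^2$ are consistent modulo left multiplication, and they define $\bP$. The same remark gives uniqueness. Invariance follows from uniqueness and Brownian scaling.
\end{proof}

The measure $\mathbf P$ is the law of $RF(\cdot\,;1)e_0$, where $F$ has law $\bP$ and $R$ is independent and uniform.

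\section{Darboux transformations}\label{sec:darboux}

Fix $\mu=|\mu|e^{i\theta}$ with $\mu^2\notin\bR$, and set $c=\cos2\theta$ and $b=\sin2\theta\ne0$.

\subsection{A Hermitian form}
Let $Q(p,q)=p'\cdot\bar q'+c\,p_0\bar q_0$. Null vectors satisfy $|q_0|\le|q'|$, so $Q$ is positive definite on every isotropic subspace. For a basis $\mathbf q=(q_1,\dots,q_j)$ of such a subspace, set
\[
Q[\mathbf q]=\det\big(Q(q_k,q_l)\big)_{k,l}>0 .
\]
If $h$ is a function of several vectors, $\nabla_ih$ is its derivative at $t=0$ when all the vectors are multiplied by $e^{-t\mu X(e_i)}$. We write $\nabla=(\nabla_1,\dots,\nabla_d)$.

\begin{lemma}\label{lem:harmonic}
The function $\nabla\log Q[\mathbf q]$ is bounded, and $\sum_i\nabla_i^2\,Q[\mathbf q]^{j-d}=0$. For a null vector $p$,
\begin{equation}\label{eq:grad}
|\nabla\log Q[p]|^2=2b^2|\mu|^2|p_0|^2/Q[p].
\end{equation}
\end{lemma}
\begin{proof}
The gradient depends only on the span of $\mathbf q$, and $\cG_j$ is compact. For the rest, we may assume $|\mu|=1$. From $\nabla_iq'=-\mu q_0e_i$ and $\nabla_iq_0=\mu\,e_i\cdot q$ we get
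\[
\nabla Q(p,q)=ib\,(\mu\bar q_0\,p'-\bar\mu p_0\,\bar q'),\qquad \sum_i\nabla_i^2Q(p,q)=2db^2p_0\bar q_0 .
\]
Choose the basis $Q$-orthonormal at the point considered, with $e_0\cdot q_1=\alpha\ge0$ and $e_0\cdot q_k=0$ for $k\ge2$. Write $Q_{kl}=Q(q_k,q_l)$. For $k,l\ge2$ we have $\nabla Q_{kl}=0$ and $|\nabla Q_{k1}|^2=b^2\alpha^2$. Since $q_1'\cdot q_1'=-\alpha^2$,
\[
|\nabla\log Q[\mathbf q]|^2=|\nabla Q_{11}|^2=4b^2\alpha^2|\operatorname{Im}(\mu q_1')|^2=2b^2\alpha^2(|q_1'|^2+c\alpha^2)=2b^2\alpha^2 .
\]
This gives \eqref{eq:grad}. Moreover,
\[
\sum_i\nabla_i^2\log Q[\mathbf q]=2db^2\alpha^2-\sum_{k,l}|\nabla Q_{kl}|^2=(d-j)\,|\nabla\log Q[\mathbf q]|^2,
\]
which is equivalent to the remaining claim.
\end{proof}

\subsection{Darboux matrices}
Let $p\neq0$ be a null vector. Let $P$ be the matrix with columns $p,\bar p,\sigma p,\sigma\bar p$, let $M=\diag(\mu,\bar\mu,-\mu,-\bar\mu)$, and let $S$ be the antisymmetric solution of
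\begin{equation}\label{eq:sylvester}
MS-SM=P^TP .
\end{equation}
It is invertible, because its Pfaffian equals
\begin{equation}\label{eq:pf}
\frac1{4|\mu|^2}\Big(\frac{(|p_0|^2+|p'|^2)^2}{\sin^2\theta}-4|p_0|^4+\frac{(|p_0|^2-|p'|^2)^2}{\cos^2\theta}\Big)=\frac{Q[p]^2}{b^2|\mu|^2}.
\end{equation}
We denote by $\wt p$ the first column of $PS^{-1}$, and set
\[
D_p(\lambda)=I+PS^{-1}(\lambda-M)^{-1}P^T .
\]
Rescaling the columns of $P$ does not change $D_p$, so $D_p$ is a smooth function of the line $p$. For $\kappa\in K$ we have $D_{\kappa p}=\kappa D_p\kappa^{-1}$.

\begin{lemma}\label{lem:matrix}
The matrix $D_p$ has the following properties.
\begin{enumerate}
\item It satisfies \eqref{eq:sym}, and $D_p(\lambda)=I+\lambda^{-1}X(y)+O(\lambda^{-2})$ at infinity, where $y=-2\nabla\log Q[p]$.
\item Its residue at $\mu$ is $\wt p\,p^T$, and $D_p(\lambda)p\to0$ as $\lambda\to\mu$.
\item The map $p\mapsto\wt p$ is an involution of the set of non-zero null vectors. Moreover, $D_{\wt p}=D_p^{-1}$ and $Q[p]Q[\wt p]=b^2|\mu|^2$.
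\item For $q\in p^\perp$, let $\wh q=\lim_{\lambda\to\mu}D_p(\lambda)q$. This induces an isomorphism $p^\perp/p\to\wt p^{\,\perp}/\wt p$ preserving the bilinear form, whose inverse is the corresponding map for $\wt p$. If $(p,q_2,\dots,q_j)$ is a basis of an isotropic subspace, then
\[
Q[\wt p,\wh q_2,\dots,\wh q_j]/Q[\wt p]=Q[p,q_2,\dots,q_j]/Q[p].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Expanding $D_p^TD_p$ and substituting \eqref{eq:sylvester} for $P^TP$ gives $I$. The other two symmetries hold because complex conjugation and $\sigma$ permute the columns of $P$. They imply that $PS^{-1}P^T=X(y)$ for some $y\in\bR^d$. We have $\nabla_iP=-X(e_i)PM$, so $\nabla_iS=P^TX(e_i)P$ by \eqref{eq:sylvester}. Hence
\[
\nabla_i\log\det S=\tr\big(X(y)X(e_i)\big)=-2y_i,
\]
and \eqref{eq:pf} gives the value of $y$.

(2) The residue is read from the definition. If $S_1$ is the first column of $S$, then \eqref{eq:sylvester} gives $D_p(\lambda)p=(\lambda-\mu)PS^{-1}(\lambda-M)^{-1}S_1$. This vanishes at $\mu$ since $S_{11}=0$.

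(3) The pair $(PS^{-1},S^{-1})$ also satisfies \eqref{eq:sylvester}. By the symmetries, the columns of $PS^{-1}$ are $\wt p,\overline{\wt p},-\sigma\wt p,-\sigma\overline{\wt p}$. So $\wt p$ is null and non-zero, the map is an involution, and $D_{\wt p}=D_p^T$. The last identity follows from \eqref{eq:pf}.

(4) The identity $D_p^TD_p=I$ gives $\wh q_1\cdot\wh q_2=q_1\cdot q_2$. Expanding $D_{\wt p}(\lambda)D_p(\lambda)q=q$ at $\mu$ shows that $\wh q\perp\wt p$, and that the map for $\wt p$ sends $\wh q$ to $q$ modulo $p$.

It remains to prove that the Hermitian form $Q_p(q)=Q(q,q)-|Q(q,p)|^2/Q[p]$ on $p^\perp/p$ is carried to $Q_{\wt p}$. After a rotation in $K$, $p$ lies in $\bC^3=\operatorname{span}(e_0,e_1,e_2)$. Then $D_p$ preserves $\bC^3$ and is the identity on the remaining coordinates. So it suffices to consider $q\in\bC^3\cap p^\perp$ with $q\cdot q=1$. For such $q$, the cross product $w=p\times q$ equals $\pm ip$. The Gram determinant of $(p,q)$ for $Q$ is $|w_0|^2+c|w'|^2$, whence
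\[
Q_p(q)=\frac{|p_0|^2+c|p'|^2}{Q[p]}=c+\frac{b^2|p_0|^2}{Q[p]}=c+\frac{|y|^2}{8|\mu|^2}
\]
by \eqref{eq:grad}. The same formula applies to $(\wt p,\wh q)$, with $-y$ in place of $y$ by (3).
\end{proof}

\subsection{Action on frames}
For $F\in\Omega$ and $q\in\bC^{d+1}$, we call $q(z)=F(z;\mu)^{-1}q$ the \emph{transport} of $q$. Set
\begin{equation}\label{eq:dressing}
\Delta_pF(z)=D_p\,F(z)\,D_{p(z)}^{-1}.
\end{equation}
Modulo $K$, this does not depend on the representative of $F(z)$.

\begin{lemma}\label{lem:dressing}
The map $\Delta_p$ is a bijection of $\Omega$ with inverse $\Delta_{\wt p}$, and $T_z\Delta_pF=\Delta_{p(z)}T_zF$. The transport of $\wt p$ by $\Delta_pF$ is $\wt{p(z)}$. For $q\perp p$, the transport of $\wh q$ by $\Delta_pF$ equals $\wh{q(z)}$ modulo $\wt{p(z)}$.
\end{lemma}
\begin{proof}
Write $D_p=(\lambda-\mu)^{-1}\wt p\,p^T+H_p(\lambda)$, so that $H_p(\mu)p=0$, and recall that $D^{-1}_{p(z)}=D^T_{p(z)}$. Since $p$ is null and $\partial_\lambda F\,F^{-1}$ is antisymmetric, $p^TF(z;\lambda)p(z)=O((\lambda-\mu)^2)$. So the product of the two polar parts in \eqref{eq:dressing} is regular at $\mu$. The two mixed terms are regular because $H_p(\mu)p=H_{p(z)}(\mu)p(z)=0$. By \eqref{eq:sym}, $\Delta_pF(z)$ is holomorphic on $\bC^*$.

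The Darboux matrices are regular at $0$ and $\infty$. Together with continuity in $z$, this shows that $\Delta_pF$ is a frame. Now consider the identity $D_pF(z)=\Delta_pF(z)D_{p(z)}$. Its residue at $\mu$ gives the transport of $\wt p$. Applying it to $q(z)$ and letting $\lambda\to\mu$ gives the transport of $\wh q$. The other claims follow from \eqref{eq:dressing} and Lemma~\ref{lem:matrix}(3).
\end{proof}

Let $D^\circ_p$ be the Darboux matrix for the parameter $1/\mu$, which has the same form $Q$. Then
\begin{equation}\label{eq:vertical}
D_p(\lambda)=D_p(0)D_p^\circ(1/\lambda),\qquad D_p(0)\in K .
\end{equation}
Indeed, the cancellation just used shows that $D_p(\lambda)D_p^\circ(1/\lambda)^T$ has no poles, so it is constant. It has determinant $1$, and by \eqref{eq:sym} it is real and maps $e_0$ to $\pm e_0$. The sign is $+$ when $p_0=0$, hence always, as $\cG_1$ is connected.

\section{Darboux transformations of the random frame}\label{sec:random}

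From now on, $\Gamma$ is the staircase with $\Gamma(2n)=(n,-n)$ and $\Gamma(2n+1)=(n+1,-n)$. Under $\bP$, $g=F\circ\Gamma$ is the development of a two-sided Brownian motion $a$, and $F$ and $a$ determine each other. We thus identify $\bP$ with the Wiener measure. All the laws of $a$ used below are absolutely continuous on bounded intervals, so they too define measures on $\Omega$.

We write $a_\pm(s)=a(\pm s)$ for $s\ge0$, and $\cF_I$ for the $\sigma$-algebra of the increments of $a$ on an interval $I$. We set $q(s)=g(s;\mu)^{-1}q$, $g_n=g(2n)$ and $A_n=g_n^{-1}g_{n+1}$. The loops $A_n$ are independent and identically distributed. The map $T_{(1,-1)}$ shifts the increments of $a$, so it is mixing. On vertical segments, $\nabla$ is understood with $1/\mu$ in place of $\mu$.

\subsection{Oseledets lines}

\begin{lemma}\label{lem:hormander}
The pair $(A_0(\mu),\partial_\lambda A_0(\mu))$ has an absolutely continuous law on the tangent group $TG$. The same holds for the development along a single unit segment.
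\end{lemma}
\begin{proof}
It suffices to treat a horizontal segment. By H\"ormander's theorem, we must check that the $1$-jets at $\mu$ of the functions $\lambda X(e_i)$ generate the real Lie algebra of $TG$. Since $d\ge2$, iterated brackets produce $\lambda\pi(\lambda^2)X(e_i)$ for every real polynomial $\pi$. Since $\mu^2\notin\bR$, the $1$-jet of $\lambda\pi(\lambda^2)$ at $\mu$ is an arbitrary element of $\bC^2$. One more bracket gives the remaining directions.
\end{proof}

We use a theorem of Guivarc'h--Raugi and Gol'dsheid--Margulis, see \cite[Theorem 10.9]{BQ}. Consider a random walk on a connected semisimple real algebraic group. If its step law has a finite logarithmic moment and generates a Zariski dense subgroup, then its Lyapunov vector lies in the open Weyl chamber. By Lemma~\ref{lem:hormander}, this applies to $g_n(\mu)^{-1}$ in the real group $G$.

Oseledets' theorem now splits $\bC^{d+1}$ into null lines $E_{\pm1},\dots,E_{\pm m}$ and, for $d$ even, a non-null line $E_0$. They satisfy $E_i\perp E_k$ for $i+k\ne0$, and
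\[
\lim_{n\to\pm\infty}\tfrac1n\log|g_n(\mu)^{-1}q|=-\gamma_i\qquad(q\in E_i\setminus\{0\}).
\]
Here $\gamma_{-i}=-\gamma_i$, with $\gamma_1>\dots>\gamma_m>0$ for $d$ even, and $\gamma_1>\dots>\gamma_{m-1}>|\gamma_m|$ for $d$ odd. The space $V_j^\pm=E_{\pm1}+\dots+E_{\pm j}$ is a function of $a_\pm$.

For $d$ odd, $E_{\pm m}$ are the two null lines of the plane orthogonal to the other $E_i$. We label them so that $V_m^+$ lies in a prescribed component of $\cG_m$. The two possible labellings differ by the exchange of $m$ and $-m$, and everything below applies to both.

\begin{lemma}\label{lem:exponents}
There are linear forms $\ell_i=-\ell_{-i}$ on $\bR^2$ such that, for all $z,w\in\bR^2$, almost surely $E_i(T_zF)=F(z;\mu)^{-1}E_i(F)$ and
\[
\log|F(nz+w;\mu)^{-1}q|=n\ell_i(z)+o(|n|)\qquad(q\in E_i\setminus\{0\},\ n\to\pm\infty).
\]
Given $z\ne0$, for almost every $\mu$ we have $\ell_i(z)\ne\ell_k(z)$ whenever $k\ne\pm i$.
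\end{lemma}
\begin{proof}
Joining $0$ to $w$ by two segments shows that $\bE\log\|F(w;\mu)\|$ is locally bounded in $w$. By stationarity,
\begin{equation}\label{eq:tempered}
\log\|F(nz;\mu)^{-1}F(nz+w;\mu)\|=o(|n|)\quad\text{almost surely.}
\end{equation}
Taken along the staircase, this gives the equivariance of $E_i$. So $\log(|q(z)|/|q|)$, for $q\in E_i$, is an integrable additive cocycle, and its mean $\ell_i(z)$ is linear. By \eqref{eq:tempered}, its Birkhoff limit along $z$ is invariant under $T_{(1,-1)}$, so it equals $\ell_i(z)$. This proves the asymptotic formula.

The angles between the lines $E_i$ are stationary, and the bilinear form is preserved. Hence $\ell_{-i}=-\ell_i$, and the $\ell_i(z)$ are the Lyapunov exponents of $F(nz;\mu)^{-1}$, in some order. For $z=(1,0)$ and $z=(0,1)$, these are the exponents of a development along a straight line. They satisfy $\ell_i\ne\ell_k$ for $k\ne\pm i$, by Lemma~\ref{lem:hormander} and the theorem quoted above. Brownian scaling then gives
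\[
(\ell_i-\ell_k)(u,v)=\alpha|\mu|^2u+\beta|\mu|^{-2}v,
\]
where $\alpha$ and $\beta$ belong to a finite set of non-zero numbers depending only, and measurably, on $\theta$. For $(u,v)\ne0$, this vanishes for at most finitely many $\mu$ on each ray.
\end{proof}

\subsection{Conditioned Brownian motions}
We work on one half of the staircase, say $s\ge0$. Let $\Sigma\in\cG_j$ have the basis $\mathbf q$. By Lemma~\ref{lem:harmonic},
\[
\rho_\Sigma(s)=\big(Q[\mathbf q(s)]/Q[\mathbf q]\big)^{j-d}
\]
is a martingale. Let $\bP_\Sigma$ be the law with density $\rho_\Sigma(s)$ on $\cF_{[0,s]}$. Under $\bP_\Sigma$, the path $a_+$ is a Brownian motion with the bounded drift $\nabla\log\rho_\Sigma$. For $j=0$, it is the Wiener measure.

Let $\nu_j$ be the probability measure on the component of $\cG_j$ containing $V_j^+$ whose density, relative to the $SO(d+1)$-invariant one, is proportional to $(Q[\mathbf q]/|q_1\wedge\dots\wedge q_j|^2)^{j-d}$.

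\begin{lemma}\label{lem:conditioning}
The Jacobian of $\Sigma\mapsto g(s;\mu)^{-1}\Sigma$ with respect to $\nu_j$ is $\rho_\Sigma(s)$. The space $V_j^+$ has law $\nu_j$, and $\bP_\Sigma$ is the conditional law of $a_+$ given $V_j^+=\Sigma$.
\end{lemma}
\begin{proof}
The tangent space of $\cG_j$ at $\Sigma$ has a filtration with quotients $\operatorname{Hom}(\Sigma,\Sigma^\perp/\Sigma)$ and $\bigwedge^2\Sigma^*$. So an element $A\in G$ fixing $\Sigma$ has there the real Jacobian $|\det A|_\Sigma|^{2(j-d)}$. Since $SO(d+1)$ is transitive on each component, the Jacobian of any $A\in G$ for the invariant measure is
\[
\big(|Aq_1\wedge\dots\wedge Aq_j|/|q_1\wedge\dots\wedge q_j|\big)^{2(j-d)} .
\]
This proves the first claim.

It follows that, under $\nu_j(\vd\Sigma)\bP_\Sigma(\vd a_+)$, the path $a_+$ is a standard Brownian motion, and $\Sigma_n=g_n(\mu)^{-1}\Sigma$ has law $\nu_j$ and is independent of $g_n$. The Cartan projection of $g_n(\mu)$ moves away from all the walls, and $\nu_j$ has a bounded density. So the distance from $\Sigma=g_n(\mu)\Sigma_n$ to the attracting point of $g_n(\mu)$, in the sense of the Cartan decomposition, tends to $0$ in probability. By Oseledets' theorem, this point converges to $V_j^+$. Thus $\Sigma=V_j^+$ almost surely.
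\end{proof}

Suppose now that $\Sigma$ has the basis $\mathbf q=(p,q_2,\dots,q_j)$. The hyperplanes of $\Sigma$ not containing $p$ form an affine space, and
\begin{equation}\label{eq:integral}
\int_{\bC^{j-1}}Q[q_2+\zeta_2p,\dots,q_j+\zeta_jp]^{j-1-d}\ud\zeta=C_{d,j}\,Q[\mathbf q]^{j-d}Q[p]^{d+1-2j}.
\end{equation}
To see this, take the $q_k$ to be $Q$-orthogonal to $p$, with Gram matrix $H$. The determinant under the integral is $(1+Q[p]\,\zeta^*H^{-1}\zeta)\det H$. A linear change of variables gives \eqref{eq:integral} with $C_{d,j}=\int(1+|\zeta|^2)^{j-1-d}\ud\zeta$, which is finite because $2j\le d+1$.

Let $\bP_{\Sigma,p}$ be the mixture of the laws $\bP_{\Sigma'}$ over these hyperplanes $\Sigma'$, with weights proportional to the integrand. Its density on $\cF_{[0,s]}$ is proportional to the right side of \eqref{eq:integral} evaluated at $\mathbf q(s)$. Finally, let $\wt\Sigma$ be the span of $\wt{\mathbf q}=(\wt p,\wh q_2,\dots,\wh q_j)$.

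\begin{lemma}\label{lem:burke}
The map $\Delta_p$ sends $\bP_\Sigma$ to $\bP_{\wt\Sigma,\wt p}$, and $\bP_{\Sigma,p}$ to $\bP_{\wt\Sigma}$.
\end{lemma}
\begin{proof}
Let $\wt g(s)=D_pg(s)D_{p(s)}^{-1}$ and $y=-2\nabla\log Q[p(s)]$. On a horizontal segment, the coefficients of $\wt g^{-1}\circ\vd\wt g$ are entire in $\lambda$, by the proof of Lemma~\ref{lem:dressing}. They are therefore given by their expansion at infinity:
\[
\wt g^{-1}\circ\vd\wt g=\lambda X(\circ\,\vd a)+X(y)X(\circ\,\vd a)-X(\circ\,\vd a)X(y).
\]
The last two terms add up to $(\circ\,\vd a)y^T-y(\circ\,\vd a)^T$. Let $\kappa(s)\in K$ have this expression as its logarithmic derivative $\kappa^{-1}\circ\vd\kappa$. Then $\wt g\kappa^{-1}$ is the development of $\wt a=\int\kappa\circ\vd a$. The It\^o correction is $\frac12(1-d)\kappa y\ud s$, so
\begin{equation}\label{eq:output}
\vd\wt a=\kappa\big(\vd a+(d-1)\nabla\log Q[p(s)]\ud s\big).
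\end{equation}
By \eqref{eq:vertical}, the same formula holds on vertical segments, for some adapted $\kappa(s)\in K$.

Thus, under $\bP_\Sigma$, the path $\wt a$ is the sum of a Brownian motion and of the covariation of $\wt a$ with $\log\eta$, where $\eta(s)=Q[\mathbf q(s)]^{j-d}Q[p(s)]^{d-1}$. Let $\wt{\mathbf q}(s)$ and $\wt p(s)$ be the transports by the development of $\wt a$. Lemmas~\ref{lem:matrix} and~\ref{lem:dressing} give
\[
\eta(s)=\mathrm{const}\cdot Q[\wt{\mathbf q}(s)]^{j-d}\,Q[\wt p(s)]^{d+1-2j}.
\]
Up to a constant, this is the density of $\bP_{\wt\Sigma,\wt p}$ evaluated at $\wt a$. So $\wt a$ solves the stochastic equation with bounded drift which, by Girsanov's theorem, characterises that law. The second claim follows by inverting the first one for $(\wt\Sigma,\wt p)$.
\end{proof}

\subsection{Measure-preserving transformations}
We now put the two halves of the staircase together.

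\begin{definition}
A \emph{configuration} consists of a null line $p$ and two isotropic subspaces $\Sigma_\pm\subset p^\perp$ with the following property. If their images in $p^\perp/p$ have dimensions $k_\pm$, the bilinear pairing between these images has rank $\min(k_+,k_-)$. The \emph{type} of the configuration is $\tau=(k_+,\epsilon_+,k_-,\epsilon_-)$, where $\epsilon_\pm=1$ if $p\subset\Sigma_\pm$ and $\epsilon_\pm=0$ otherwise. We set $\tau^*=(k_+,1-\epsilon_+,k_-,1-\epsilon_-)$.
\end{definition}

By Witt's theorem, the configurations of type $\tau$ form a single orbit $\cM_\tau$ of $O(d+1,\bC)$. Draw a point of $\cM_\tau$ with a fixed smooth positive density, and then draw $a_\pm$ independently with laws $\bP_{\Sigma_\pm}$. Let $\bQ_\tau$ be the law of $(p,a)$.

\begin{lemma}\label{lem:types}
The map $(p,F)\mapsto(\wt p,\Delta_pF)$ sends $\bQ_\tau$ to a measure equivalent to $\bQ_{\tau^*}$.
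\end{lemma}
\begin{proof}
Replacing $\Sigma_\pm$ by $\Sigma_\pm+p$ fibres $\cM_\tau$ over $\cM=\cM_{(k_+,1,k_-,1)}$, and the fibres are products of the affine spaces in \eqref{eq:integral}. Up to equivalence, $\bQ_\tau$ is therefore obtained by drawing $(p,\Sigma_\pm)\in\cM$, and then $a_\pm$ with law $\bP_{\Sigma_\pm}$ if $\epsilon_\pm=1$, or $\bP_{\Sigma_\pm,p}$ if $\epsilon_\pm=0$. By Lemma~\ref{lem:matrix}, $(p,\Sigma_\pm)\mapsto(\wt p,\wt\Sigma_\pm)$ is a smooth involution of $\cM$. We conclude by Lemma~\ref{lem:burke}.
\end{proof}

We need three families of types.
\begin{equation}\label{eq:table}
\begin{array}{l|l|l}
\text{type}&(\Sigma_+,\Sigma_-)&p\text{ is a null line in}\\ \hline
\tau_j=(j-1,1,j-1,0),\ j\le m&(V^+_j,V^-_{j-1})&E_j\\
\tau'_j=(j,1,j-1,0),\ j<m&(V^+_{j+1},V^-_{j-1})&E_j+E_{j+1}\\
\tau'_m=(m-1,0,m-1,0),\ d\text{ even}&(V^+_{m-1},V^-_{m-1})&E_m+E_0+E_{-m}
\end{array}
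\end{equation}
In each case, $\cM_\tau$ fibres over the set of pairs $(\Sigma_+,\Sigma_-)$ whose pairing has maximal rank, which is open and of full measure. The fibre consists of the null lines in $\Sigma_+\cap\Sigma_-^\perp$ in the first two rows, and in $\Sigma_+^\perp\cap\Sigma_-^\perp$ in the third.

By Lemma~\ref{lem:conditioning}, the law of $a$ under $\bQ_\tau$ is then equivalent to $\bP$, and the second column holds almost surely. Given $a$, the line $p$ has a positive density on the set described in the third column. When $d$ is odd and $\dim\Sigma_+=m$, this applies separately to the two components of $\cG_m$, which correspond to the two labellings.

For $i\ne0$, define $B_iF=\Delta_{E_i(F)}F$.

\begin{proposition}\label{prop:backlund}
The maps $B_i$ preserve $\bP$ and commute with the translations. Moreover, $B_{-1}=B_1^{-1}$, and $B_1^2$ is ergodic on $\Omega/K$.
\end{proposition}
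\begin{proof}
\textbf{Step 1: Invariance.} Commutation follows from Lemmas~\ref{lem:dressing} and~\ref{lem:exponents}. The type $\tau_j^*$ is obtained from $\tau_j$ by exchanging the two halves of the staircase. So Lemma~\ref{lem:types} shows that the law of $B_jF$ is absolutely continuous. Being invariant under the ergodic map $T_{(1,-1)}$, it equals $\bP$. For $j=1$, the same lemma gives $\wt p=E_{-1}(B_1F)$, whence $B_{-1}B_1=\mathrm{Id}$. Negative indices are symmetric.

\noindent\textbf{Step 2: Ergodicity.} Let $f$ be a bounded function on $\Omega/K$ invariant under $B_1$. The line $g(s;\mu)^{-1}E_1$ is a $K$-equivariant function of the increments of $a$ after $s$. Hence composition with $B_1$ preserves the class of $K$-invariant $\cF_{[s,\infty)}$-measurable functions. If $f'=\bE[f|\cF_{[s,\infty)}]$, then $f'\circ B_1$ is thus a conditional expectation of $f'$. It has the same $L^2$ norm, so it equals $f'$. The same argument with $B_{-1}$ applies to $\cF_{(-\infty,s]}$. By independence of increments, $f_s=\bE[f|\cF_{[0,s]}]$ is invariant for every $s\ge0$.

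On $s\ge0$, the map $B_{-1}$ acts as $\Delta_p$, where $p=E_{-1}$ is independent of $a_+$ and has a positive density. So, for almost every $p$, we have $f_s\circ\Delta_p=f_s$ almost surely for all rational $s$. By Lemma~\ref{lem:burke} and its proof, $\wt a$ is a Brownian motion of the filtration $(\cF_{[0,s]})$ under $\bP_p$. Hence $f_s$ is a martingale under $\bP_p$ as well as under $\bP$.

Write $\vd f_s=\beta_s\cdot\vd a$. Girsanov's theorem gives $\beta_s\cdot\nabla\log Q[p(s)]=0$ for almost all $(s,a,p)$. For fixed $(s,a)$, the line $p(s)$ runs over $\cG_1$. The set of values of $\nabla\log Q$ is $K$-invariant and, by \eqref{eq:grad}, not reduced to $0$, so it spans $\bR^d$. Thus $\beta=0$ and $f_s$ is constant. Applying this to the translates of $f$, we find that $f$ is constant.

So $B_1$ is ergodic, and the invariant $\sigma$-algebra of $B_1^2$ has at most two atoms. It is preserved by the mixing map $T_{(1,-1)}$, hence trivial.
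\end{proof}

\subsection{Adding a soliton}
We call \emph{adjacent} the following pairs of indices:
\begin{itemize}
\item $\{j,j+1\}$ and $\{-j,-j-1\}$, for $1\le j<m$;
\item $\{m-1,-m\}$ and $\{1-m,m\}$, if $d$ is odd;
\item $\{m,-m\}$, if $d$ is even.
\end{itemize}
They form a connected graph on $\{\pm1,\dots,\pm m\}$. For an adjacent pair $\{i,k\}$, let $\cN_{ik}(F)$ be the complex curve of null lines in $E_i+E_k$, or in $E_m+E_0+E_{-m}$ in the last case.

\begin{proposition}\label{prop:soliton}
Let $Z\subset\Omega$ be a Borel set with $\bP(Z)=0$, and let $\{i,k\}$ be adjacent. Then $\Delta_pF\notin Z$ for almost every $\mu$, $\bP$-almost every $F$ and almost every $p\in\cN_{ik}(F)$.
\end{proposition}
\begin{proof}
Exchanging the two halves or the two labellings if necessary, we may assume that $(p,F)$ is described by a type $\tau_j'$ in \eqref{eq:table}, where $j\le d/2$. Let $\cD=\cM_{(\tau'_j)^*}$. For a point of $\cD$, both spaces $\Sigma_\pm$ have dimension $j$, and $p=\Sigma_-\cap\Sigma_+^\perp$. So we may regard $\cD$ as an orbit in $\cG_j\times\cG_j$.

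For $x=(\mu,\Sigma_+,\Sigma_-)$ with $(\Sigma_+,\Sigma_-)\in\cD$, let $\bP_x=\bP_{\Sigma_+}\otimes\bP_{\Sigma_-}$, with the parameter $\mu$. By Lemma~\ref{lem:types}, it suffices to prove that $\int\bP_x(Z)\ud x=0$. We may restrict $x$ to a small relatively compact open set $O$, and fix a closed disc $U\subset\bC^*$ containing the corresponding values of $\mu$ well inside.

\noindent\textbf{Step 1: $\cD$ is a hypersurface.} Let $W=\Sigma_+^\perp\cap\Sigma_-^\perp$. If $j<m$, let $q$ span the line $\Sigma_+\cap\Sigma_-^\perp$, which is different from $p$. If $j=m$, then $W$ is a plane containing $p=\Sigma_+\cap\Sigma_-$, and we take $q\in W\setminus p$. In both cases,
\begin{equation}\label{eq:position}
\text{for each sign, one of $p,q$ lies in $\Sigma_\pm$ and the other in $\Sigma_\pm^\perp$.}
\end{equation}
Under the pairing $(q\wedge p,Y)\mapsto q\cdot Yp$, the Lie algebra of the stabiliser of $\Sigma$ has the annihilator $\Sigma\wedge\Sigma^\perp$. Now
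\[
(\Sigma_+\wedge\Sigma_+^\perp)\cap(\Sigma_-\wedge\Sigma_-^\perp)=\big((W\cap\Sigma_+)\wedge W\big)\cap\big((W\cap\Sigma_-)\wedge W\big)=\bC\,q\wedge p .
\]
So $\cD$ has complex codimension one. If tangent vectors to $\cG_j\times\cG_j$ are represented by pairs $(Y_+,Y_-)$ of antisymmetric matrices, the tangent space of $\cD$ is given by $q\cdot(Y_+-Y_-)p=0$. We choose the vectors $p=p_x$ and $q=q_x$ smoothly near $\overline O$.

\noindent\textbf{Step 2: A map between manifolds of equal dimension.} Fix $a$ and an integer $L$, and set
\[
\Psi_L(x)=\big(g_L(\mu)^{-1}\Sigma_+,\ g_{-L}(\mu)^{-1}\Sigma_-\big)\in\cG_j\times\cG_j .
\]
Write $p_{x,n}=g_n(\mu)^{-1}p_x$ and $q_{x,n}=g_n(\mu)^{-1}q_x$. For $x,x'\in O$, with first coordinates $\mu,\mu'$, define
\[
c_L(x,x')=\sum_{n=-L}^{L-1}q_{x,n}\cdot\frac{A_n(\mu)A_n(\mu')^{-1}-I}{\mu-\mu'}\,p_{x',n},
\]
extended by continuity to $\mu=\mu'$. The sum telescopes:
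\begin{equation}\label{eq:green}
(\mu-\mu')\,c_L(x,x')=q_{x,L}\cdot p_{x',L}-q_{x,-L}\cdot p_{x',-L}.
\end{equation}
Similarly, $c_L(x,x)=q_x\cdot(Y_L-Y_{-L})p_x$, where $Y_n=\partial_\lambda g_n(\mu)g_n(\mu)^{-1}$.

The differential of $\Psi_L$ is the composition of two maps. The first is the identity on the tangent space of $\cD$, and sends $\partial_\mu$ to $-(Y_L,Y_{-L})$. The second is the differential of the action of $(g_L(\mu)^{-1},g_{-L}(\mu)^{-1})$. By Step 1 and Lemma~\ref{lem:conditioning}, the real Jacobian for fixed smooth volumes satisfies
\begin{equation}\label{eq:jac}
\operatorname{Jac}\Psi_L(x)\ge C_O^{-1}\,|c_L(x,x)|^2\,\rho_{x,L},
\end{equation}
where $\rho_{x,L}$ is the density of $\bP_x$ on $\cF_{[-2L,2L]}$.

\noindent\textbf{Step 3: Good events.} For an integer $J\ge1$ and rational numbers $\beta_\pm$, let $\cE_L(x)\in\cF_{[-2L,2L]}$ be the event that
\begin{gather*}
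|q_{x,\pm n}|\le Je^{(\beta_\pm-1/J)n},\qquad |p_{x,\pm n}|\le Je^{-(\beta_\pm+1/J)n}\qquad(0\le n\le L),\\
\sup_U\|A_n\|\le J(1+|n|)\quad(-L\le n<L),\qquad |c_L(x,x)|\ge1/J .
\end{gather*}
We claim that, for almost every $x$, $\bP_x$-almost every $a$ belongs to $\liminf_L\cE_L(x)$ for some $(J,\beta_\pm)$.

Both projections $\cD\to\cG_j$ are submersions. By Lemma~\ref{lem:conditioning}, for almost every $x$ we have $V_j^\pm=\Sigma_\pm$ under $\bP_x$, and any given almost sure property of $a_+$ or of $a_-$ remains valid. As $n\to\pm\infty$, transported vectors of $V_j^\pm$ grow at an exponential rate at most $-\gamma_j$, and those of $(V_j^\pm)^\perp$ at a rate strictly less than $\gamma_j$. In view of \eqref{eq:position}, the first line holds for suitable parameters. The bound on $A_n$ follows from integrability. In particular, $c_L(x,x)$ converges to a limit $c_\infty$.

It remains to see that $c_\infty\ne0$. It is the sum of $q_x\cdot\partial_\lambda A_0(\mu)A_0(\mu)^{-1}p_x$ and of a function of $A_0(\mu)$ and of the increments of $a$ outside $[0,2]$. The densities $\rho_{x,L}$ depend on $a|_{[0,2]}$ only through $A_0(\mu)$. So, given $A_0(\mu)$ and the other increments, $\partial_\lambda A_0(\mu)$ has the same law under $\bP_x$ as under $\bP$. This law is absolutely continuous by Lemma~\ref{lem:hormander}. Since $q_x\wedge p_x\ne0$, the claim follows.

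\noindent\textbf{Step 4: Injectivity.} Fix $(J,\beta_\pm)$, and suppose that $a\in\cE_L(x)\cap\cE_L(x')$. By Cauchy's estimate, the $n$-th terms of $c_L(x,x')$ and $c_L(x,x)$ are bounded by $C(1+|n|)^2e^{-2|n|/J}$. Their difference is at most $C_n\operatorname{dist}(x,x')$. The constants depend neither on $a$ nor on $L$. So there is $\varepsilon>0$, independent of $a$ and $L$, such that $c_L(x,x')\ne0$ if $\operatorname{dist}(x,x')<\varepsilon$.

Suppose in addition that $\Psi_L(x)=\Psi_L(x')$. By \eqref{eq:position}, both terms on the right of \eqref{eq:green} vanish. Hence $\mu=\mu'$, and then $x=x'$.

\noindent\textbf{Step 5: Conclusion.} Let $O'\subset O$ have diameter less than $\varepsilon$. Step 4, the area formula and \eqref{eq:jac} give
\[
\int_{O'}\mathbf 1_{\cE_L(x)}\,\rho_{x,L}\ud x\le C_OJ^2\operatorname{vol}(\cG_j\times\cG_j)=:C'
\]
for every $a$ and $L$. If an event $H$ depends on a bounded interval, we integrate over $H$ and let $L\to\infty$. By Fatou's lemma,
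\[
\int_{O'}\bP_x\big(H\cap\liminf_L\cE_L(x)\big)\ud x\le C'\,\bP(H).
\]
By the monotone class theorem, this holds for all Borel sets $H$. We take $H=Z$, and sum over countably many sets $O'$ and parameters $(J,\beta_\pm)$. Step 3 then gives $\int_O\bP_x(Z)\ud x=0$.
\end{proof}

\section{Ergodic properties of the field}\label{sec:ergodic}

\subsection{The Kolmogorov property}
We use the following facts from the Rokhlin--Sinai theory \cite{Rok}, for an invertible measure-preserving map of a standard probability space. There is a largest factor of zero entropy, called the Pinsker $\sigma$-algebra. For a finite partition, the forward and backward tail $\sigma$-algebras coincide modulo null sets. If they are trivial for an increasing generating sequence of finite partitions, the Pinsker $\sigma$-algebra is trivial. Finally, a Kolmogorov automorphism of a non-trivial space is mixing of all orders and has countable Lebesgue spectrum.

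\begin{proof}[Proof of Theorem~\ref{thm:2}]
Fix $z\ne0$. The group $O(d+1)$ preserves $\mathbf P$, because the scheme is equivariant. The $\sigma$-algebra $\cI$ of $O(d+1)$-invariant events is generated by the functions
\[
\psi=\phi(w)\cdot\phi(w')=F(w;1)e_0\cdot F(w';1)e_0,
\]
where $w,w'$ have rational coordinates. These are functions on $\Omega/K$. We first show that $T_z$ is a Kolmogorov automorphism on $\cI$.

\noindent\textbf{Step 1: Tail events.} For each $\psi$, almost every level $t$ satisfies
\begin{equation}\label{eq:level}
\bP(|\psi-t|\le\varepsilon)=O(\varepsilon),
\end{equation}
since monotone functions are differentiable almost everywhere. It therefore suffices to prove tail triviality for a partition generated by finitely many sets $\{\psi\le t\}$ satisfying \eqref{eq:level}.

The \emph{name} of $F\in\Omega$ is the sequence of the atoms containing $T_{nz}F$, for $n\in\mathbb Z$. Let $f$ be the indicator function of a tail event. It has two Borel versions $f^+$ and $f^-$, defined on all of $\Omega$, such that $f^\pm$ takes equal values on any two frames whose names agree for all large $\pm n$. Let $Z=\{f^+\ne f^-\}$. We fix $\mu$ for which both the last conclusion of Lemma~\ref{lem:exponents} and the conclusion of Proposition~\ref{prop:soliton} hold.

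\noindent\textbf{Step 2: The two sides of the soliton.} Let $\{i,k\}$ be an adjacent pair. By Lemma~\ref{lem:exponents}, we may assume that $\ell_i(z)>\ell_k(z)$. For the pair $\{m,-m\}$ this follows from $\ell_m(z)\ne\ell_0(z)=0$, and $\ell_0(z)$ then lies strictly between the two values.

Almost every $p\in\cN_{ik}(F)$ has non-zero components in $E_i$ and in $E_k$. For each $w$, the line $p(nz+w)$ is then exponentially close to the transport of $E_i$ as $n\to+\infty$, and to that of $E_k$ as $n\to-\infty$.

By \eqref{eq:dressing}, $\psi(T_{nz}\Delta_pF)$ is the scalar product of
\[
F(nz+w;1)\,D_{p(nz+w)}(1)^{-1}e_0
\]
with the same vector for $w'$. The first matrix is real orthogonal, and $D_p(1)$ is a smooth function on the compact manifold $\cG_1$. Hence $\psi(T_{nz}\Delta_pF)-\psi(T_{nz}B_iF)$ tends to $0$ exponentially as $n\to+\infty$.

Since $B_i$ preserves $\bP$, \eqref{eq:level} and the Borel--Cantelli lemma give $|\psi(T_{nz}B_iF)-t|\ge n^{-2}$ for large $n$. So the names of $\Delta_pF$ and $B_iF$ agree for large $n$. In the same way, those of $\Delta_pF$ and $B_kF$ agree for large $-n$. By Proposition~\ref{prop:soliton}, for almost all $F$ and $p$,
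\[
f(B_iF)=f^+(\Delta_pF)=f^-(\Delta_pF)=f(B_kF).
\]
The graph of adjacent pairs is connected, so $f\circ B_1=f\circ B_{-1}$. By Proposition~\ref{prop:backlund}, $f$ is constant.

\noindent\textbf{Step 3: Rotations.} Let $\Pi$ be the Pinsker $\sigma$-algebra of $T_z$ for $\mathbf P$. It is preserved by $O(d+1)$ and by $T=T_{(1,-1)}$, and we have shown that $\Pi\cap\cI$ is trivial. The map $T$ is mixing for $\mathbf P$, because $\phi$ is determined by $\phi\circ\Gamma$, which is a stationary Brownian motion on $\bS^d$.

Suppose that $\Pi$ is not trivial. By the Peter--Weyl theorem, there is a non-zero, square integrable, $\Pi$-measurable equivariant map $h$ with values in a non-trivial irreducible unitary representation of $O(d+1)$. It has mean zero. The inner product $\langle h\circ T^k,h\circ T^l\rangle$ is measurable for $\Pi\cap\cI$, so it is almost surely equal to its mean. This mean is a positive constant for $k=l$, and tends to $0$ as $|k-l|\to\infty$. That is impossible for a sequence of vectors in a finite-dimensional space.
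\end{proof}

\subsection{Decay of the two-point function}
The law of $\phi$ is not Lorentz invariant, as noted in \cite[Remark 4.13]{BJ}. The law of the frame is nevertheless preserved by the boosts $\cS_r$, which also rescale $\lambda$. We use them in a shearing argument, of the kind familiar from horocycle flows.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $z=(u,v)$. If $uv\le0$, the points $0$ and $z$ lie on a down-right path, and the expectation equals $e^{-d(|u|+|v|)/2}$. By symmetry, we may thus assume that $u\ge v>0$ and that $u$ is large.

Let $\chi_s=\phi(0,0)\cdot\phi(s,0)=e_0\cdot g_+(s;1)e_0$, where $g_+$ is the development along the $u$-axis. Then $\chi_s\circ\cS_r=e_0\cdot g_+(r^{-2}s;r)e_0$. Let $1\le r\le2$. It\^o's formula, applied to the traces of the orthogonal matrices $g_+(s;r)g_+(s;1)^{-1}$ and $g_+(r^{-2}s;r)^{-1}g_+(s;r)$, gives
\[
\|\chi_s\circ\cS_r-\chi_s\|_{L^2}^2\le Cs(r-1).
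\]
We have $T_z\cS_r=\cS_rT_{z_r}$ with $z_r=(r^{-2}u,r^2v)$. Since $\cS_r$ preserves $\bP$,
\[
\Cov(\chi_s,\chi_s\circ T_z)=\Cov(\chi_s,\chi_s\circ T_{z_r})+O\big(\sqrt{s(r-1)}\big).
\]
For $1\le s\le\sqrt u$, we can choose at least $C^{-1}\sqrt u/s$ values of $r\in[1,1+u^{-1/2}]$ for which the first coordinates of the $z_r$ are $s$-separated. The segments $z_r+[0,s]\times\{0\}$ are then non-overlapping parts of one down-right path, so the variables $\chi_s\circ T_{z_r}$ are independent. Averaging over these $r$ gives
\[
|\Cov(\chi_s,\chi_s\circ T_z)|\le Cs^{1/2}u^{-1/4}.
\]

Let $n=\lfloor u^{1/6}\rfloor$ and $W=\frac1n\sum_{k=1}^n\phi(k,0)\,\phi(u+k,v)^T$. Then $\bE\,\phi(0)\cdot\phi(z)=\bE\tr W$. Using the Hilbert--Schmidt norm and $\bE\chi_s=e^{-ds/2}$, we obtain
\begin{align*}
|\bE\tr W|^2&\le(d+1)\,\bE\|W\|^2=\frac{d+1}{n^2}\sum_{k,l=1}^n\bE\big[\chi_{|k-l|}\,(\chi_{|k-l|}\circ T_z)\big]\\
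&\le C\big(n^{-1}+n^{1/2}u^{-1/4}\big)\le Cu^{-1/6}.\qedhere
\end{align*}
\end{proof}

\end{document}
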